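\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{exmp}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{ques}[Thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BT}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
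\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}

\begin{document}
\title{On permutation gauging by an arbitrary finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every modular category $\CC$ and every finite permutation group $G$, we construct the $G$-crossed permutation extension from the Reshetikhin--Turaev invariants of branched covers. It can be taken unitary when $\CC$ is unitary. We compute the modular data of all gaugings of the permutation action, which proves Bantay's formula for arbitrary modular categories. Liu and Ruan treated the case $G=\BZ/2\BZ$. We also show that the TQFT of the gauged theory is a sum over covers in every genus. Finally, if $\CC$ comes from a completely rational conformal net, we prove that our category is the representation category of the permutation orbifold.
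\end{abstract}
\maketitle

\section{Introduction}

The reconstruction program asks whether every unitary modular category comes from a conformal field theory \cite{EG22}. It suggests that each construction with conformal field theories has a purely categorical counterpart, and permutation orbifolds are a good test. Here one takes $n$ copies of a theory and passes to the fixed points of a permutation group $G$. Bantay \cite{Ban98,Ban02} found the $S$- and $T$-matrices of this orbifold for all $G$ by physical arguments, and explained them through covering surfaces; see also \cite{BHS98}. Rigorous results include the classification of the sectors for conformal nets \cite{LX04,KLX05} and the $S$-matrix of cyclic orbifolds of vertex operator algebras \cite{DXY22}.

For a modular category $\CC$, the corresponding operation is to gauge the permutation action on $\CC^{\boxtimes n}$ \cite{Mug05,CGPW16}. Gannon and Jones \cite{GJ19} proved that this is always possible, by showing that an obstruction vanishes. Their argument does not single out a gauging or give its modular data. Evans and Gannon \cite{EG22} showed that, already for $\CC=\Vect$, the gauging realized by a conformal net depends on the central charge modulo $24$. So it cannot be built from $\CC$ alone.

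Several works go beyond existence. Barmeier and Schweigert \cite{BS11} introduced the idea, on which we build, of evaluating the theory of $\CC$ on covers. They obtain a weakly rigid extension for every $G$ and work out the case $\BZ/2\BZ$; a general rigidity criterion was found later in \cite{EP24}. Schweigert and Woike \cite{SW20} treat permutation orbifolds of extended field theories without framing anomaly. Fusion rules are studied in \cite{EJP19,Del19}. Liu and Ruan \cite{LR24} constructed the $\BZ/2\BZ$ gauging with its unitary structure, computed its modular data, and asked for the extension to cyclic groups. In \cite{LR26} they study braidings on the related multi-interval Jones--Wassermann subfactors.

In this paper we treat all groups. Let $G$ be a finite group acting on a set $\Omega$ with $n$ elements. Let $I$ be the set of simple objects of $\CC$, and fix a central charge $c\in\BR$. It determines a square root $\delta$ of $\dim\CC$ and a representation $\rho$ of $\SL_2(\BZ)$ (Section \ref{sec:mod}). The set
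\[
\LL=\{(g,X):\ g\in G,\ X\colon\Omega\to I,\ X\circ g=X\}
\]
carries the action $h(g,X)=(hgh^{-1},X\circ h^{-1})$. Below, $\kappa$ runs over the cycles of $g$ on $\Omega$, fixed points included.

\begin{Thm}\label{thm:A}
There is a spherical $G$-crossed braided fusion category $\DD$ with the following properties.
\begin{enumerate}
\item $\DD_e$ is $\CC^{\boxtimes\Omega}$ with the permutation action.
\item The simple objects of $\DD$ are the elements of $\LL$. The object $x=(g,X)$ has degree $g$ and dimension $d_x=\prod_\kappa\delta^{|\kappa|-1}d_{X(\kappa)}$.
\item If $x_i=(g_i,X_i)$ and $g_1\cdots g_m=e$, then $\Hom_\DD(1,x_1\otimes\dots\otimes x_m)$ is the state space of $\CC$ on the branched cover of $S^2$ with monodromies $g_i$ and colours $X_i$. Up to scalars, braids act by their lifts to the cover.
\item If $\CC$ is unitary and $\delta>0$, then $\DD$ is unitary.
\end{enumerate}
\end{Thm}

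Every $G$-crossed braided extension of the permutation action is a twist $\DD^\omega$ by a class $\omega\in H^3(G,\BC^\times)$. We write $\CC\wr_\omega G$ for the equivariantization $(\DD^\omega)^G$, and omit $\omega$ when it is trivial. A simple object $Y$ of $\CC\wr_\omega G$ consists of an orbit in $\LL$ and an irreducible projective representation of a stabilizer. It has a character $\chi_Y(x,h)$, defined for $hx=x$ and zero for $x$ outside the orbit.

To state the modular data we use Bantay's matrices \cite{Ban03}
\[
\Lambda(a/q)=T^{-a/q}\,\rho\begin{pmatrix}a&*\\ q&d\end{pmatrix}T^{-d/q},\qquad q>0,\ \gcd(a,q)=1 .
\]
They depend only on $a/q\in\mathbb Q/\BZ$. If $g,h$ commute and $O\subset\Omega$ is an orbit of $\langle g,h\rangle$, let $k'$ be the order of $h$ on $O$. There is an integer $b'$ with $g^{|O|/k'}=h^{b'}$ on $O$, and we put $\beta_O(g,h)=b'/k'\in\mathbb Q/\BZ$.

\begin{Thm}\label{thm:B}
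For all $\CC$, $G$ and $\omega$, the category $\CC\wr_\omega G$ is modular with central charge $nc$, and
\begin{align*}
S^{eq}_{Y',Y}&=\frac1{|G|}\sum_{\substack{x=(g,X),\ x'=(h,X')\\ hx=x,\ gx'=x'}}
\overline{\chi_Y(x,h)}\ \overline{\chi_{Y'}(x',g)}\ \prod_O\Lambda\big(\beta_O(g,h)\big)_{X'(O),X(O)},\\
T^{eq}_{Y,Y}&=\frac{\chi_Y(x,g)}{\chi_Y(x,e)}\prod_\kappa\big(T^{1/|\kappa|}\big)_{X(\kappa),X(\kappa)}\qquad\text{for $x=(g,X)$ in the orbit of $Y$.}
\end{align*}
\end{Thm}

Our next theorem extends the twisted/untwisted correspondence of Table \ref{tab} from the sphere to all surfaces and $3$-manifolds. We write $\tau$ for Reshetikhin--Turaev invariants and $V$ for state spaces.

\begin{Thm}\label{thm:C}
For a closed $3$-manifold $M$ and a closed surface $F$,
\[
\tau_{\CC\wr G}(M)=\sum_{[P]}\frac{e^{2\pi\ii c\,\mathrm{def}(P)/24}}{|\Aut P|}\,\tau_\CC(P\times_G\Omega),
\qquad
V_{\CC\wr G}(F)\cong\bigoplus_{[P]}V_\CC(P\times_G\Omega)^{\Aut P}.
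\]
Here $P$ runs over the principal $G$-bundles on $M$, respectively $F$, and $\mathrm{def}(P)$ is the signature defect \eqref{eq:def}. The isomorphisms commute with all cobordisms.
\end{Thm}

\begin{table}[h]
\centering
\begin{tabular}{c|c}
Original category $\CC$ & $\DD$ and $\CC\wr G$\\ \hline
State spaces of branched covers of $S^2$ & Morphism spaces\\
Lifts of braids & Crossed braiding\\
Lens spaces branched over the Hopf link & $S$-matrix\\
Sum over the covers of $M$ & Invariant of $M$
\end{tabular}
\caption{The twisted/untwisted correspondence}\label{tab}
\end{table}

We then show that $\CC\wr G$ is the gauging that conformal field theory selects. For holomorphic nets this is due to Evans and Gannon \cite{EG22}.

\begin{Thm}\label{thm:D}
Let $\cA$ be a completely rational, diffeomorphism covariant net with central charge $c$, and let $G\le S_n$. Then
\[
\Rep\big((\cA^{\otimes n})^G\big)\simeq\Rep(\cA)\wr G
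\]
as braided fusion categories, where the right side is formed with $c$. If $\delta>0$, this is an equivalence of modular categories. The right side depends only on $\Rep(\cA)$, $G$ and $c\bmod 24$.
\end{Thm}

As a last application, the mapping class group representations of $\CC$ on all closed surfaces occur inside the braid group representations of a single object of $\CC\wr S_3$ (Corollary \ref{cor:F}).

The paper is organized as follows. Section 2 fixes notation and collects known results. In Section 3 we express the framing anomaly by a local Chern--Simons term, which can be pulled back to covers. Section 4 uses this to define an invariant of ribbon graphs with $G$-bundles. We prove Theorem \ref{thm:A} in Section 5 and Theorem \ref{thm:B} in Section 6. Section 7 contains Theorems \ref{thm:C} and \ref{thm:D} and the application to mapping class groups. Section 8 lists some questions.

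\section{Some background}

\subsection{Preliminaries of modular categories}\label{sec:mod}
We work over $\BC$ and follow \cite{BK01,Tur}. Let $d_j$ and $\theta_j$ be the dimension and twist of $j\in I$, and let $p^\pm=\sum_j\theta_j^{\pm1}d_j^2$. A \emph{central charge} for $\CC$ is a real number $c$ with $e^{2\pi\ii c/4}=p^+/p^-$. One exists, since this ratio is a root of unity. Fix $c$, and fix real numbers $\Delta_j$ with $\theta_j=e^{2\pi\ii\Delta_j}$ and $\Delta_1=0$. For $\alpha\in\BR$ put
\[
\zeta^\alpha=e^{2\pi\ii c\alpha/24},\qquad\theta_j^\alpha=e^{2\pi\ii\alpha\Delta_j},\qquad T^\alpha=\operatorname{diag}(\theta_j^\alpha\zeta^{-\alpha}),\qquad\delta=p^+\zeta^{-3}.
\]
Then $\delta^2=\dim\CC$. Replacing $c$ by $c+4$ changes the sign of $\delta$, so for unitary $\CC$ we can always arrange $\delta>0$.

Let $\delta S_{ij}$ be the value of the $0$-framed Hopf link with linking number $-1$ and colours $i,j$. Then $(ST)^3=S^2$ and $S^4=1$. The representation $\rho$ sends $s=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ to $S$ and $t=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ to $T$.

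\subsection{Preliminaries of gauging}\label{sec:gauge}
A $G$-crossed braided fusion category $\DD=\bigoplus_g\DD_g$ has a $G$-action and natural isomorphisms $c_{x,y}\colon x\otimes y\to g(y)\otimes x$ for $x\in\DD_g$; see \cite[Section 4.4]{DGNO}. Its equivariantization $\DD^G$ is braided by $c_{x,y}$ followed by the equivariant structure of $y$. If the grading is faithful and $\DD_e$ is nondegenerate, then $\DD^G$ is nondegenerate \cite[Proposition 4.56]{DGNO}. A $G$-invariant spherical structure passes to $\DD^G$.

Let $\omega$ be a normalized $3$-cocycle whose values are roots of unity. The category $\Vect_G^\omega$, with its positive spherical structure, is $G$-crossed braided, and its equivariantization is the centre $Z(\Vect_G^\omega)$. Put
\[
\DD^\omega=\bigoplus_g\DD_g\boxtimes(\Vect_G^\omega)_g ,
\]
with the diagonal action and braiding. This multiplies the associator of $\DD$ by $\omega$. Suppose $\DD$ is faithfully graded and $\DD_e$ is nondegenerate. By \cite[Theorems 1.3 and 7.12]{ENO10}, see also \cite{CGPW16}, every faithfully graded $G$-crossed braided extension of $\DD_e$ with the same categorical action on $\DD_e$ is equivalent to some $\DD^\omega$. The equivalence can be taken to be the identity on $\DD_e$ with its action.

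\subsection{Preliminaries of Reshetikhin--Turaev theory}
All manifolds are oriented. The invariant $\tau(N)$ of a closed $3$-manifold containing a $\CC$-coloured ribbon graph is multiplicative under disjoint union. On $S^3$ it is $\delta^{-1}$ times the value of the graph. Surgery on a $0$-sphere multiplies it by $\delta$. If $N'$ arises from $N$ by surgery on a framed knot $K$, and $W$ is the trace of the surgery, then
\begin{equation}\label{eq:surg}
\tau(N')=\delta^{-1}\zeta^{-3\sigma(W)}\sum_jd_j\,\tau(N,K\text{ coloured by }j),
\end{equation}
where $\sigma$ is the signature.

We use the following facts from \cite[Chapters IV and V]{Tur}. The invariant extends to a projective TQFT whose state spaces are spanned by the vectors of $3$-manifolds with graphs and are nondegenerately paired. The state space of a marked sphere is the corresponding morphism space of $\CC$. Dimensions factorize: the dimension for a surface is the sum over $j\in I$ of the dimensions for the surface cut along a circle and closed by two discs marked $j$ and $j^*$. If $\CC$ is unitary and $\delta>0$, the TQFT is unitary.

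\section{Localizing the anomaly}

We combine Witten's gravitational counterterm \cite{Wit89} with the universal construction of \cite{BHMV95}. A \emph{connection} on a manifold means a linear connection on its tangent bundle. It is always a product on a collar of the boundary. For a closed $3$-manifold $N=\partial W$ with connection $\nabla$, extend $\nabla$ over $W$ and put
\[
\epsilon(N)=\epsilon(N,\nabla)=3\sigma(W)-\int_Wp_1\in\BR,\qquad Z(N)=\zeta^{\epsilon(N)}\tau(N).
\]
Here $p_1$ is the Pontryagin form. The signature theorem and Novikov additivity show that $\epsilon$ is well defined.

\begin{lem}\label{lem:eps}
\begin{enumerate}
\item If an orientation-reversing diffeomorphism of $N$ preserves $\nabla$, then $\epsilon(N)=0$.
\item $\epsilon(N,\nabla')-\epsilon(N,\nabla)=\int_N\cs(\nabla,\nabla')$, for a $3$-form $\cs$ that is natural under local diffeomorphisms and vanishes on open sets where $\nabla=\nabla'$.
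\end{enumerate}
\end{lem}
\begin{proof}
For (1), note that $\epsilon(-N)=-\epsilon(N)$. For (2), attach to $W$ the cylinder $N\times[0,1]$ with the linear path of connections, and integrate $-p_1$ along $[0,1]$.
\end{proof}

In particular, for a principal $G$-bundle $P$ on a closed $3$-manifold $M$, the number
\begin{equation}\label{eq:def}
\mathrm{def}(P)=\epsilon(P\times_G\Omega)-n\,\epsilon(M)
\end{equation}
does not depend on the connection on $M$, if the cover carries the pulled back connection.

\subsection{State spaces}
The \emph{cap} $\BD$ is the unit disc with the Levi-Civita connection of a fixed $O(2)$-invariant metric, equal to $dr^2+d\varphi^2$ near $\partial\BD$. A \emph{tube} is a flat $\BD$-bundle with structure group $SO(2)$ over an interval or a circle, with the locally product connection.

The core of a tube has no preferred framing, so we adopt the following rule. \emph{To colour a core by $j$, give it any framing and multiply by $\theta_j^{-\alpha}$, where $\alpha\in\BR$ is the number of right-handed turns that the framing makes relative to the flat structure.} An extra full turn multiplies $\tau$ by $\theta_j$, so the result does not depend on the framing.

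A \emph{decorated surface} $\Sigma$ is a closed surface with a connection and with disjoint caps, embedded up to rotation, whose centres carry signs and colours in $I$. A \emph{filling} of $\Sigma$ is a compact $3$-manifold with boundary $\Sigma$, with a connection and a coloured ribbon graph ending at the centres. Ribbons may arrive in any direction; when two fillings are glued, we join the ribbons by the rule above. Let $V(\Sigma)$ be the vector space spanned by the fillings of $\Sigma$, modulo the radical of the pairing $Z(N\cup N')$ with the fillings $N'$ of $-\Sigma$. Isomorphisms of decorated surfaces act linearly on these spaces.

\begin{prop}\label{prop:tqft}
\begin{enumerate}
\item $V(\Sigma)$ is isomorphic to the Reshetikhin--Turaev state space, by a map sending each filling to a nonzero multiple of its usual vector. Moreover $V(\Sigma\sqcup\Sigma')=V(\Sigma)\otimes V(\Sigma')$.
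\item The product cylinder acts as the identity. The value of $Z$ on the mapping torus of an automorphism of $\Sigma$ is its trace on $V(\Sigma)$.
\item If $\CC$ is unitary and $\delta>0$, then gluing to the mirror image is a positive definite form on $V(\Sigma)$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Consider a surgery as in \eqref{eq:surg} that leaves the connection unchanged outside a solid torus $U$. Then $\epsilon(N')-\epsilon(N)=3\sigma(W)-\int_Wp_1$, and the integrand can be taken to vanish away from $U$. The signatures cancel. Hence $Z(N')=\lambda\sum_jd_jZ(N,K\text{ coloured by }j)$, where $\lambda\neq0$ depends only on the connections on $U$ and on its replacement. Surgery on a $0$-sphere and a change of connection likewise multiply $Z$ by nonzero local constants. Being local, these identities hold between fillings.

Fix connected manifolds $N_0$ and $N_0'$ with connections, bounding $\Sigma$ and $-\Sigma$. Any filling becomes connected after surgeries on $0$-spheres, and then arises from $N_0$ by surgery on a link. So $V(\Sigma)$ is spanned by the graphs in $N_0$, and the radical is detected by the graphs in $N_0'$. The Reshetikhin--Turaev space has the same description, and on $N_0\cup N_0'$ the invariant $Z$ is a fixed nonzero multiple of $\tau$. This gives the isomorphism. The map $V(\Sigma)\otimes V(\Sigma')\to V(\Sigma\sqcup\Sigma')$ is injective because $Z$ is multiplicative, and the dimensions agree.

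(2) By Lemma \ref{lem:eps}(2), attaching a cylinder changes $\epsilon$ by a constant independent of the fillings. A double has $\epsilon=0$ with or without a cylinder in the middle, so the constant is zero. By (1), the cylinder is then the canonical element of $V(\Sigma)\otimes V(-\Sigma)$, which gives the trace formula.

(3) Take $N_0'=-N_0$. Then $\epsilon(N_0\cup N_0')=0$, so the form is the usual one.
\end{proof}

\subsection{The torus}
Give $\BT=\BR^2/\BZ^2$ its affine connection, and put $m=(1,0)$ and $l=(0,1)$. The group $\SL_2(\BZ)$ preserves the connection, so it acts linearly on $V(\BT)$. Let $H=\BD\times\BR/\BZ$, with boundary $\BT$, meridian $m$ and longitude $l$. Colouring its core by $j$ gives a basis $e_j$ of $V(\BT)$. Mirror images are always taken with the edges reversed. The mirror images $e_j^*$ form the dual basis, because $\epsilon(-H\cup H)=0$.

For $\alpha\in\BR$, the shear $(z,u)\mapsto(e^{2\pi\ii\alpha u}z,u)$ of $\BD\times\BR$ carries the product tube to a tube structure that descends to $H$. Call it $H_\alpha$. It agrees with $H$ near the boundary, and its flat direction is $l+\alpha m$.

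\begin{lem}\label{lem:torus}
The action of $\SL_2(\BZ)$ in the basis $e_j$ is $\rho$. Replacing $H$ by $H_\alpha$ in a closed manifold changes $\epsilon$ by $-\alpha$. The tube $H_\alpha$ with core $j$ represents $T^\alpha_{jj}e_j$, and its mirror image represents $T^{-\alpha}_{jj}e_j^*$.
\end{lem}
\begin{proof}
The change in $\epsilon$ is $f(\alpha)=\int_H\cs(\nabla_0,\nabla_\alpha)$. Applying the shear by $\beta$ on $\BD\times[0,1]$ gives $f(\alpha+\beta)-f(\beta)=f(\alpha)$. As $f$ is continuous, $f(\alpha)=a\alpha$, with $a$ independent of $\CC$. The framing $l$ makes $-\alpha$ turns relative to the flat direction. So $H_\alpha$ represents $\theta_j^\alpha\zeta^{a\alpha}e_j$, and the mirror image has the inverse factor. The case $\alpha=1$ shows that $t$ acts by $\zeta^{a+1}T$.

The manifold $-H\cup_sH$ is $S^3$, and the cores form the Hopf link with linking number $-1$. A reflection of $\BT$ extends over both solid tori, so $\epsilon=0$ and $s$ acts by $S$. The relation $(st)^3=s^2$ now gives $\zeta^{3(a+1)}=1$, that is, $c(a+1)\in8\BZ$. This holds for every $\CC$ and $c$. The central charges $3k/(k+2)$ of $SU(2)_k$ have an accumulation point, so $a=-1$.
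\end{proof}

\section{Graphic calculus on branched covers}

\subsection{$G$-graphs}
For $p,q\geq0$ fix a ball $B_{p,q}$ with a connection. We draw it as a cube with a row of $p$ caps on the bottom face and $q$ caps on the top face. We choose $B_{q,p}$ to be the mirror image of $B_{p,q}$ in a horizontal plane. Ribbon graphs will be thickened: each coupon is a copy of some $B_{p,q}$, and each edge is a tube trivialized by its framing. A connection on the ambient manifold $M$ is \emph{adapted} if it is given by these models near the graph. The \emph{exterior} is the closure of the complement of the thickened graph.

Let $P$ be a principal right $G$-bundle on the exterior. The $n$-sheeted cover $P\times_G\Omega$ inherits a connection. Over the boundary of a meridian disc it is a union of circles. A circle that covers $k$ times is identified with $\partial\BD$, up to rotation, by dividing the angle by $k$. Attach a cap to each circle. As the disc moves along an edge, these caps sweep out tubes. Their connections fit with that of the cover, because $(r,\varphi)\mapsto(r,k\varphi)$ preserves the connection near $\partial\BD$.

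\begin{defn}
A \emph{$G$-colouring} of a ribbon graph is such a bundle $P$, together with a colour in $I$ for the core of each of these tubes. It determines a decorated surface over the boundary of each coupon. A \emph{$G$-graph} is a $G$-coloured graph with a filling of each of these surfaces. Gluing in the fillings gives a $3$-manifold $\widetilde M$ with a connection and a $\CC$-coloured graph.
\end{defn}

Let $p\in P$ lie over the framing curve of an edge. The meridian with linking number $+1$ lifts to a path from $p$ to $pg$; we call $g$ its holonomy. Let $X(a)$ be the colour of the core next to $[p,a]$. Then $x=(g,X)\in\LL$ is the \emph{label read at $p$}. The label read at $ph$ is $h^{-1}x$.

For a $G$-graph $\Gamma$ in $M=S^3$, define
\begin{equation}\label{eq:bracket}
\langle\Gamma\rangle=\delta^n\,\zeta^{-n\epsilon(S^3,\nabla)}\,Z(\widetilde M).
\end{equation}

\begin{lem}
$\langle\Gamma\rangle$ does not depend on the adapted connection $\nabla$, and is an isotopy invariant.
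\end{lem}
\begin{proof}
Two adapted connections differ only in the exterior, where the cover has $n$ sheets. By Lemma \ref{lem:eps}(2), the change in $\epsilon(\widetilde M)$ is $n$ times the change in $\epsilon(S^3)$. An isotopy carries one adapted connection to another.
\end{proof}

\begin{prop}\label{prop:links}
\begin{enumerate}
\item The unknot with label $x=(g,X)$ and framing $\alpha\in\{0,1\}$ has value $d_x\theta_x^\alpha$, where $d_x$ is as in Theorem \ref{thm:A} and $\theta_x=\zeta^n\prod_\kappa T^{1/|\kappa|}_{X(\kappa),X(\kappa)}$.
\item Let $x=(g,X)$ and $x'=(h,X')$ satisfy $hx=x$ and $gx'=x'$. The $0$-framed Hopf link with linking number $-1$ and labels $x,x'$ has value $\delta^n\prod_O\Lambda(\beta_O(g,h))_{X'(O),X(O)}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Write $S^3=-H\cup_sH_\alpha$, so that $\epsilon(S^3)=-\alpha$. A cycle $\kappa$ of length $k$ contributes the component $-H\cup_sH_{\alpha/k}$ to the cover, with one core, coloured by $j=X(\kappa)$. By Lemma \ref{lem:torus} its invariant is $S_{1j}T_{jj}^{\alpha/k}=\delta^{-1}d_jT_{jj}^{\alpha/k}$. Now apply \eqref{eq:bracket}.

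(2) Write $S^3=-H\cup_sH$, with $x$ on the core of $H$. Here $\epsilon(S^3)=0$. The holonomies along $(m,l)$ are $(g,h^{-1})$ on $\partial H$, and $(h,g)$ on the boundary of the other solid torus. The components of the cover correspond to the orbits $O$ of $\langle g,h\rangle$.

Fix $O$. Let $k,k'$ be the orders of $g,h$ on $O$, and put $r=|O|/k$ and $r'=|O|/k'$. Choose $b,b'$ with $h^r=g^b$ and $g^{r'}=h^{b'}$ on $O$. The covers of the two boundary tori are the quotients of $\BR^2$ by the column lattices of
\[
A=\begin{pmatrix}k&b\\0&r\end{pmatrix},\qquad A'=\begin{pmatrix}k'&-b'\\0&r'\end{pmatrix}.
\]
Use these matrices to identify both covers with $\BT$. The flat direction of the tube over $H$ is $(0,r)=(b,r)-\frac bk(k,0)$, so this tube is $H_{-b/k}$. Likewise the other tube is the mirror image of $H_{b'/k'}$. They are glued by
\[
\gamma=A'^{-1}sA=\frac1{|O|}\begin{pmatrix}b'k&bb'-rr'\\ kk'&k'b\end{pmatrix}=:\begin{pmatrix}a&*\\q&d\end{pmatrix}\in\SL_2(\BZ).
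\]
By Lemma \ref{lem:torus}, the invariant of this component is the $(X'(O),X(O))$ entry of $T^{-b'/k'}\rho(\gamma)T^{-b/k}$. Since $a/q=b'/k'$ and $d/q=b/k$, this matrix is $\Lambda(b'/k')$.
\end{proof}

\subsection{The category of $G$-graphs}
This subsection is a variant of Turaev's calculus of $G$-tangles \cite[Chapter VI]{TurH}. The objects of $\TT$ are words $w$ in letters $x^\pm$, with $x\in\LL$; the sign $+$ marks an upward strand. The degree $|w|\in G$ is the product of the elements $g^{\pm1}$, from left to right.

A morphism is an isotopy class of $G$-graphs in $\BR^2\times[0,1]$, with the bundle trivialized in front of the graph. Its source and target are read at the bottom and the top, along straight paths from the front. Composition is stacking, and the tensor product is juxtaposition. The bundles glue uniquely, because their restrictions to the bottom and top planes are determined by the words. An element $h\in G$ acts by replacing the trivializing section $p_0$ by $p_0h^{-1}$.

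\begin{lem}\label{lem:T}
$\TT$ is a strict $G$-crossed braided category, with a strict action and a $G$-invariant pivotal structure.
\end{lem}
\begin{proof}
Seen from above, the meridian of an upward strand runs counterclockwise. A counterclockwise loop from the front around a word $w$ passes the strands from right to left, so its holonomy is $|w|$. The loops around all lower and around all upper endpoints are homotopic. Hence morphisms preserve the degree.

Suppose a strand passes behind $w$ from right to left. The two straight paths joining it to the front differ by the loop around $w$, so its label changes from $y$ to $|w|y$. Thus the positive crossing is an isomorphism $c_{w,w'}\colon w\otimes w'\to(|w|w')\otimes w$. For the same reason, a graph $f$ slid behind $w$ becomes $|w|f$, while a graph slid in front of other strands is unchanged. This is the naturality of $c$. The two hexagon identities and the $G$-invariance of $c$ are equalities of diagrams. Cups and caps give the dualities, and the pivotal axioms are planar isotopies.
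\end{proof}

\section{Permutation extension}

Extend $\TT$ and \eqref{eq:bracket} linearly. For an endomorphism $f$, let $\tr f$ be the value of its closure. The left and right closures are isotopic in $S^3$, so they have the same value. Call $f\colon w\to w'$ \emph{negligible} if $\tr(f'f)=0$ for all $f'\colon w'\to w$. The complement of a ball in $S^3$ is a ball, so every closed graph containing $f$ is isotopic to the closure of some $f'f$. Hence the negligible morphisms form a tensor ideal. It is $G$-stable, because \eqref{eq:bracket} does not involve the trivialization.

\begin{defn}
$\DD$ is the additive envelope of the quotient of the linearized category $\TT$ by the negligible morphisms.
\end{defn}

The structures of Lemma \ref{lem:T} descend to $\DD$. If $w,w'$ have the same degree and lengths $p,q$, they determine a decorated surface $\Sigma_{w,w'}$ over $\partial B_{p,q}$. A filling $N$ of it gives a single coupon $[N]\colon w\to w'$.

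\begin{prop}\label{prop:hom}
The map $N\mapsto[N]$ induces an isomorphism $V(\Sigma_{w,w'})\cong\Hom_\DD(w,w')$, and
\begin{equation}\label{eq:pair}
\tr([N'][N])=\delta^nZ(N\cup N').
\end{equation}
\end{prop}
\begin{proof}
Place a $G$-graph $f\colon w\to w'$ inside $B=B_{p,q}$. Choose a connection $\nabla_f$ adapted to $f$ that agrees near $\partial B$ with the model connection $\nabla_B$. The cover of $(B,f)$ is a filling $N_f$ of $\Sigma_{w,w'}$. Replacing $f$ by $[N_f]$ in a closed graph leaves $\widetilde M$ unchanged, and changes the connection of $S^3$ only in $B$. Therefore
\begin{equation}\label{eq:collapse}
f=\zeta^{-n\int_B\cs(\nabla_B,\nabla_f)}\,[N_f]\quad\text{in }\DD.
\end{equation}
So single coupons span all morphism spaces.

The closure of $[N'][N]$ is isotopic to the graph obtained by writing $S^3$ as the double of $B$, with a product cylinder in the middle. For this connection $\epsilon(S^3)=0$, and \eqref{eq:pair} follows from Proposition \ref{prop:tqft}(2). Hence a combination of coupons is negligible exactly when it is zero in $V(\Sigma_{w,w'})$.
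\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For the empty word, $\Sigma_{\emptyset,\emptyset}$ consists of $n$ spheres, so $\End(1)=\BC$. Since $\langle\emptyset\rangle=1$, a closed graph is the scalar $\langle\Gamma\rangle$. Thus $\tr$ is the categorical trace and $\DD$ is spherical.

(2) If $x=(g,X)$ and $y=(g,X')$, then $\Sigma_{x,y}$ has one twice marked sphere for each cycle of $g$. So $\End(x)=\BC$, and $\Hom(x,y)=0$ for $x\neq y$.

Let $w$ be a word of degree $g$. The trace pairing is nondegenerate, so composition $\Hom(w,x)\times\Hom(x,w)\to\End(x)=\BC$ is a perfect pairing. Let $m_x$ be its rank, and choose dual bases $u^{x,a}$ and $u_{x,a}$. The elements $u_{x,a}u^{x,b}$ are matrix units. They span a subalgebra of $\End(w)$ of dimension $\sum_xm_x^2$. Now cut $\Sigma_{w,w}$ along the preimage of the equator, which has one circle for each cycle of $g$. Factorization gives
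\[
\dim\End(w)=\sum_{x=(g,X)}\dim V(\Sigma_{w,x})\dim V(\Sigma_{x,w})=\sum_xm_x^2 .
\]
So the subalgebra is all of $\End(w)$, the diagonal matrix units add up to the identity, and $w\cong\bigoplus_xx^{\oplus m_x}$. Hence $\DD$ is a faithfully graded fusion category with simple objects $\LL$. The dimensions are given by Proposition \ref{prop:links}(1).

(1) Consider words in letters $(e,X)^\pm$. Then $\Sigma_{w,w'}=\Omega\times\partial B$. Send a morphism $\boxtimes_af_a$ of $\CC^{\boxtimes\Omega}$ to the coupon filled by $\Omega\times B$, with $f_a$ in the $a$-th ball. This is bijective on morphism spaces by Proposition \ref{prop:hom}, and it commutes strictly with $G$.

For a diagram made of such coupons, crossings, cups and caps, the cover is $\Omega\times B$ with the corresponding diagram of $\CC$ on each sheet. The scalar in \eqref{eq:collapse} cancels the change of connection on the $n$ sheets. So our map respects composition, tensor products, braidings and dualities. It is essentially surjective onto $\DD_e$ by (2).

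(3) The first assertion is Proposition \ref{prop:hom}. By \eqref{eq:collapse}, composing with a braid amounts, up to a scalar, to attaching the cover of $S^2\times[0,1]$ branched along the braid. This is the mapping cylinder of the lifted diffeomorphism.

(4) Define $f^\dagger$ by reflecting in a horizontal plane, reversing the edges, taking mirror images of the fillings and conjugating scalars. This preserves labels. It conjugates \eqref{eq:bracket}, because it conjugates $\tau$ and changes the sign of $\epsilon$. So it descends to a dagger structure on $\DD$, compatible with $\otimes$ and with $G$. The form $\tr(f^\dagger f)$ is positive definite by \eqref{eq:pair} and Proposition \ref{prop:tqft}(3). The reflection of a crossing is its inverse, so the braiding is unitary.
\end{proof}

If $G\le S_n$, extension of the structure group turns $G$-graphs into $S_n$-graphs with the same covers. By Proposition \ref{prop:hom}, the category $\DD$ for $G$ is then the part of the category for $S_n$ that is graded by $G$.

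\section{Equivariantization theory}

The group $G$ acts strictly on $\DD$ and permutes the set $\LL$ of simple objects. So an object of $\CC\wr_\omega G$ has the form
\[
Y=\bigoplus_{x\in\LL}Y_x\otimes x .
\]
Here $\bigoplus_xY_x$ is an object of $Z(\Vect_G^\omega)$, the space $Y_{(g,X)}$ has degree $g$, and each $h\in G$ maps $Y_x$ to $Y_{hx}$. The object is simple when it is supported on one orbit and the stabilizer $G_x$ acts irreducibly on $Y_x$. The cocycle of this projective action is the usual transgression of $\omega$ at $g$; for $\omega=1$ the action is linear. For $h\in G_x$, let $\chi_Y(x,h)$ be the trace of $h$ on $Y_x$.

On the summand indexed by $x=(g,X)$ and $x'$, the braiding of $Y$ and $Y'$ is
\begin{equation}\label{eq:braid}
(y\otimes y'\mapsto gy'\otimes y)\otimes c_{x,x'} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The category is modular by Section \ref{sec:gauge}. Traces can be computed in $\DD^\omega$, and $d_Y=|Gx|\,\chi_Y(x,e)\,d_x$.

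The twist satisfies $\theta_Yd_Y=\tr c_{Y,Y}$. By \eqref{eq:braid}, only the summands with $x'=x$ contribute to this trace. Each contributes $\chi_Y(x,g)\tr c_{x,x}$, and $\tr c_{x,x}=d_x\theta_x$ by Proposition \ref{prop:links}(1). Hence
\begin{equation}\label{eq:twist}
\theta_Y=\frac{\chi_Y(x,g)}{\chi_Y(x,e)}\,\theta_x .
\end{equation}

Sum over the simple $Y$ on a fixed orbit. The sum $\sum_Y\chi_Y(x,e)\chi_Y(x,g)$ is the trace of $g$ on the twisted regular representation of $G_x$. It equals $|G_x|$ if $g=e$, and $0$ otherwise. So the first Gauss sum is $|G|(p^+)^n$. The dimension is $|G|\dim\DD=|G|^2\delta^{2n}$. It follows that $nc$ is a central charge, with associated square root $|G|\delta^n$. Multiplying \eqref{eq:twist} by $\zeta^{-n}$ gives $T^{eq}$.

Finally, $|G|\delta^nS^{eq}_{Y',Y}$ is the trace of $(c_{Y',Y}c_{Y,Y'})^{-1}$. By \eqref{eq:braid}, the summand indexed by $x=(g,X)$ and $x'=(h,X')$ is mapped to itself exactly when $gx'=x'$ and $hx=x$. On such a summand the double braiding is the tensor product of $h$ on $Y_x$, of $g$ on $Y'_{x'}$, and of $c_{x',x}c_{x,x'}$. The first two operators have finite order, so their inverses have traces $\overline{\chi_Y(x,h)}$ and $\overline{\chi_{Y'}(x',g)}$. The trace of the inverse of the third is given by Proposition \ref{prop:links}(2).
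\end{proof}

The fusion rules of $\CC\wr_\omega G$ now follow from the Verlinde formula.

\begin{exmp}
Let $G=\BZ/p\BZ$ act on itself, with $p$ prime and $\omega=1$. The simple objects in the twisted sectors are triples $(g,j,\psi)$, with $g\neq e$, $j\in I$ and $\psi$ a character of $G$. If $g=h^b$, then
\[
S^{eq}_{(h,i,\psi'),(g,j,\psi)}=\tfrac1p\,\overline{\psi(h)\psi'(g)}\,\Lambda(b/p)_{ij},\qquad
\theta_{(g,j,\psi)}=\psi(g)\,\theta_j^{1/p}\zeta^{p-1/p}.
\]
For $p=2$ we have $\Lambda(1/2)=T^{1/2}ST^2ST^{1/2}$, and we recover the formulas of \cite[Section 7]{LR24}.
\end{exmp}

\section{Some applications}

\subsection{The Reshetikhin--Turaev TQFT of the gauged theory}
Put $\EE=\CC\wr G$ and $\delta_\EE=|G|\delta^n$. Section 3, applied to $\EE$ and $nc$, gives $Z_\EE$ and $V_\EE$. We compare them with a sum over bundles in the style of \cite{FQ93}. General results relating equivariantization to orbifolds of TQFTs are in \cite{SW20,CMRSS24,HPRW25}; here we argue directly.

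Let $\Gamma\subset M$ be an $\EE$-coloured ribbon graph, with an adapted connection, and let $Q$ be a $G$-colouring of it. Along an edge coloured by $Y$, the spaces $Y_x$ form a local system: $x$ is the label read at $p$, and the spaces for $p$ and $ph$ are identified by the action of $h$. A morphism of $\EE$ has components of the form (linear map of multiplicity spaces)$\,\otimes\,$(element of $\Hom_\DD(w,w')$). By equivariance, it gives an element at each coupon that does not depend on $p$.

Represent the second factors by fillings, and contract the first factors along the edges. This gives a linear combination $\Gamma_Q$ of $G$-graphs. For example, a closed edge contributes $\chi_Y(x,h)$, where $h$ is the holonomy of its framing curve. For closed $M$, define
\[
\ZZ(M,\Gamma)=\sum_{[Q]}\frac{Z(\text{cover of }\Gamma_Q)}{|\Aut Q|}.
\]

Let $F$ be a closed surface with a connection and with parametrized caps, whose centres are signed and coloured by simple objects of $\EE$. A $G$-colouring $P$ of $F$ gives a decorated surface $\widetilde F_P$. Let $Y_P$ be the tensor product of the multiplicity spaces at the marked points, or of their duals, according to the signs. Put
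\[
W(F)=\bigoplus_{[P]}\big(V(\widetilde F_P)\otimes Y_P\big)^{\Aut P},\qquad
\langle v,v'\rangle=\sum_{[P]}\frac{\langle v_P,v'_P\rangle}{|\Aut P|}.
\]
This is a perfect pairing of $W(F)$ with $W(-F)$. If $\partial M=F$, define $\ZZ(M,\Gamma)\in W(F)$ as follows. Its $P$-component is the sum of the covers of $\Gamma_Q$, over the classes of pairs $(Q,\phi\colon Q|_F\cong P)$, with weights $|\Aut(Q,\phi)|^{-1}$. A colouring of $M\cup_FM'$ is a pair of colourings with an isomorphism over $F$. Counting these with their automorphisms gives
\begin{equation}\label{eq:glue}
\ZZ(M\cup_FM')=\langle\ZZ(M),\ZZ(M')\rangle .
\end{equation}

\begin{Thm}\label{thm:tqft}
$Z_\EE(M,\Gamma)=\ZZ(M,\Gamma)$ for all closed $M$. For every $F$, the map $(M,\Gamma)\mapsto\ZZ(M,\Gamma)$ induces an isomorphism $V_\EE(F)\cong W(F)$, and these isomorphisms commute with all cobordisms.
\end{Thm}
\begin{proof}
Both invariants are multiplicative. Under a change of adapted connection, both are multiplied by $\zeta^{n\int\cs}$.

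\emph{The sphere.} Evaluate a diagram of $\Gamma\subset S^3$ in $\DD$, and expand the colour of each arc as $\bigoplus_xY_x\otimes x$. By the Wirtinger presentation, the labellings that can contribute are the $G$-colourings trivialized at the front. By \eqref{eq:braid}, the multiplicity spaces are transported at crossings as in the local systems above. So the value of $\Gamma$ is $\sum_Q\langle\Gamma_Q\rangle$, summed over trivialized colourings. Such a sum is $|G|$ times the sum over classes with weights $|\Aut Q|^{-1}$. Now \eqref{eq:bracket} gives $Z_\EE(S^3,\Gamma)=\ZZ(S^3,\Gamma)$.

\emph{The torus.} Let $x=(g,X)$ and $h\in G_x$. Let $v(x,h)$ be the cover of $H$ with core labelled $x$ and with holonomy $h$ along $l$. It is a union of tubes $H_\alpha$, one for each orbit of $\langle g,h\rangle$. For fixed $(g,h)$, Lemma \ref{lem:torus} shows that the $v(x,h)$ form a basis of the state space of the covering tori, and that their mirror images form the dual basis. Isomorphisms of bundles permute these vectors. Thus $W(\BT)$ is the space of $G$-invariant functions of the pairs $(x,h)$.

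Under this identification, $\ZZ(H,Y)$ is $\chi_Y$, and the mirror image gives $\overline{\chi_Y}$. By character theory, the $\chi_Y$ with $Y$ simple form a basis of $W(\BT)$, and the $\overline{\chi_Y}$ form the dual basis. The coefficient of $\chi_Y$ in $s\ZZ(H,\emptyset)$ is therefore the invariant of an unknot in $S^3$. By the first step,
\[
s\,\ZZ(H,\emptyset)=\sum_Y\frac{d_Y}{\delta_\EE}\,\ZZ(H,Y).
\]
The same identity holds in $V_\EE(\BT)$, by Lemma \ref{lem:torus}.

\emph{Closed manifolds.} Present a connected $M$ by surgery on a link in $S^3$ that misses $\Gamma$. Choose the connection so that each surgery solid torus is a copy of $H$, glued by $s$. By \eqref{eq:glue} and the last identity, $\ZZ(M,\Gamma)$ and $Z_\EE(M,\Gamma)$ are the same linear combination of invariants of graphs in $S^3$. So they are equal.

\emph{State spaces.} A colouring of $F\times S^1$ is a colouring of $F$ with an automorphism. By Proposition \ref{prop:tqft}(2) and averaging over $\Aut P$,
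\[
\dim W(F)=\ZZ(F\times S^1)=Z_\EE(F\times S^1)=\dim V_\EE(F).
\]
By \eqref{eq:glue}, the pairing between the spans of the vectors $\ZZ(M,\Gamma)$ in $W(F)$ and $W(-F)$ has rank $\dim V_\EE(F)$. So these spans are the whole spaces, and the stated map is well defined and bijective. It commutes with cobordisms by \eqref{eq:glue}.
\end{proof}

Theorem \ref{thm:C} is the case without graphs and marked points.

\subsection{Permutation orbifolds of conformal nets}
Let $G=S_n$. Following the strategy of Evans and Gannon in the holomorphic case \cite{EG22}, we determine the class $\omega$ from the twists in a few sectors. Let $R$ consist of those among
\[
(12),\quad(123),\quad(1234),\quad(12)(34),\quad(12)(34)(56)
\]
that lie in $S_n$.

\begin{lem}\label{lem:detect}
A class in $H^3(S_n,\BC^\times)$ is trivial if it is trivial on $\langle g\rangle$ for all $g\in R$.
\end{lem}
\begin{proof}
The group $H^3(S_n,\BC^\times)=H^4(S_n,\BZ)$ has order $2,6,24,24,48$ for $n=2,3,4,5$ and $n\geq6$, respectively; see \cite{Nak60,EG22}. It suffices to show that the image of the restriction map is at least this large.

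Let $c_1,c_2$ be the Chern classes of the permutation representation, and let $\upsilon$ be the integral Bockstein of its third Stiefel--Whitney class. The classes $c_1^2$ and $\upsilon$ are $2$-torsion. On the group generated by a product of $j$ disjoint transpositions, $c_2,c_1^2,\upsilon$ restrict to $\binom j2,\,j,\,\binom j3$ in $\BZ/2\BZ$. On the group generated by a $k$-cycle, the total Chern class is $\prod_{j<k}(1+j\xi)$, with $\xi$ a generator of $H^2$. So $c_2$ restricts to a generator for $k=3$ and $k=4$.

Let $n\geq6$, and suppose $a_1c_2+a_2c_1^2+a_3\upsilon$ restricts trivially. The cases $j=1,2,3$ show in turn that $a_2,a_1,a_3$ are even. The $3$-cycle and the $4$-cycle then give $12\mid a_1$. So the image has at least $48$ elements. For $n=4,5$ the same argument without $\upsilon$ gives $24$ elements. For $n=3$ it gives $6$, and for $n=2$ the class $c_1^2$ gives $2$.
\end{proof}

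Let $\FF$ be a spherical $S_n$-crossed braided extension of $\CC^{\boxtimes n}$ with the permutation action. Let $g\in R$ be a product of $r$ cycles of length $k>1$. A simple $x\in\FF_g$ lifts to the $\langle g\rangle$-equivariantization, uniquely up to a character. So the $k$-th power $\theta_x^k$ of its twist is well defined. For each fixed point $a$ of $g$, the $a$-th factor $\CC$ lifts canonically. Put
\[
\nu_g(\FF)=\sum_xd_x^2\,\theta_x^k ,
\]
summed over the simple $x\in\FF_g$ whose double braiding with all these factors is trivial. Another spherical structure extending that of $\CC^{\boxtimes n}$ differs from the given one by a character $S_n\to\{\pm1\}$. It therefore gives the same $\nu_g$.

\begin{prop}\label{prop:unique}
$\FF$ is equivalent to $\DD$ as a crossed braided category if
\begin{equation}\label{eq:nu}
\nu_g(\FF)=\big((\dim\CC)^{k-1}\,p^+\,\zeta^{k^2-1}\big)^r\qquad\text{for all }g\in R.
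\end{equation}
The category $\DD$ satisfies \eqref{eq:nu}. In particular, up to equivalence it depends only on $\CC$ and $c\bmod24$.
\end{prop}
\begin{proof}
By Section \ref{sec:gauge} we may take $\FF=\DD^\omega$. Let $x=(g,X)$. The sheet of a fixed point $a$ is unbranched, so the double braiding of $x$ with the $a$-th factor is that of $X(a)$ in $\CC$. It is trivial exactly when $X(a)=1$. For the objects $x$ in the sum, \eqref{eq:twist} gives
\[
d_x^2\theta_x^k=\omega_g\prod_{|\kappa|=k}(\dim\CC)^{k-1}d_{X(\kappa)}^2\theta_{X(\kappa)}\zeta^{k^2-1}.
\]
Here $\omega_g$ is the $k$-th power of the twist of a simple object of degree $g$ in $Z(\Vect^\omega_{\langle g\rangle})$. The map $\omega|_{\langle g\rangle}\mapsto\omega_g$ identifies $H^3(\langle g\rangle,\BC^\times)$ with the group of $k$-th roots of unity; see \cite[Section 2.2]{EG22}.

Summing over $X$, we find that $\nu_g(\DD^\omega)$ is $\omega_g$ times the right side of \eqref{eq:nu}. That side is nonzero. So \eqref{eq:nu} holds if and only if $\omega$ is trivial on each $\langle g\rangle$, and Lemma \ref{lem:detect} applies.
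\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\CC=\Rep(\cA)$. We use three known results.
\begin{enumerate}
\item The twisted solitons of $\cA^{\otimes n}$ form a unitary $S_n$-crossed braided extension $\FF$ of $\Rep(\cA^{\otimes n})=\CC^{\boxtimes n}$, with the permutation action. For $G\le S_n$, the equivariantization of $\bigoplus_{g\in G}\FF_g$ is $\Rep((\cA^{\otimes n})^G)$ \cite{KLM01,Mug05}.
\item The simple objects of $\FF_g$ are the tensor products, over the cycles of $g$, of solitons $\pi_j$ with $j\in I$. For a cycle of length $k$, the soliton $\pi_j$ has index $(\dim\CC)^{k-1}d_j^2$, and its conformal weights lie in
\[
\frac{\Delta_j}k+\frac{(k^2-1)c}{24k}+\frac1k\BZ .
\]
For $k=1$ it is the representation $j$. See \cite{LX04} and \cite[Sections 6--9]{KLX05}.
\item The twist of a sector is $e^{2\pi\ii L_0}$ \cite{GL96}.
\end{enumerate}
The objects counted in $\nu_g(\FF)$ are those with the vacuum at every fixed point. So (2) and (3) give \eqref{eq:nu}, with $\zeta$ formed from the central charge $c$ of the net.

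We check that $c$ is a central charge for $\CC$ in our sense, as was observed in \cite{KLX05}. Take $n=2$, and form $\DD$ with some central charge $c_0$ of $\CC$. Then $\FF\simeq\DD^\omega$ for some $\omega$, and comparing $\nu_{(12)}$ gives $e^{2\pi\ii(c-c_0)/8}=\omega_{(12)}=\pm1$. So $c-c_0\in4\BZ$, as required.

Now form $\DD$ with $c$. Proposition \ref{prop:unique} gives $\FF\simeq\DD$. Restrict to $G$ and equivariantize. If $\delta>0$, all dimensions on both sides are positive, so the spherical structures agree as well.
\end{proof}

\subsection{Mapping class groups and property F}
A braided fusion category has \emph{property F} if the braid group representations on the tensor powers of its objects have finite images \cite{NR11}. The $\BZ/2\BZ$ gauging sees the symmetric mapping class groups \cite{LR24}. With three sheets we obtain the whole mapping class groups.

Let $S_3$ act on three points. Let $Y\in\CC\wr S_3$ be the simple object supported on the labels $(g,1)$ with $g$ a transposition, with the trivial representation of the stabilizer.

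\begin{Cor}\label{cor:F}
For every genus $\mathsf g$, a subgroup of the braid group $B_{2\mathsf g+4}$ preserves a subspace of $\Hom_\DD(1,Y^{\otimes(2\mathsf g+4)})$, and its projective image there is the image of the whole mapping class group on $V_\CC(\Sigma_{\mathsf g})$. So if $\CC\wr S_3$ has property F, then $\CC$ has finite projective mapping class group images for all closed surfaces.
\end{Cor}
\begin{proof}
Choose a word $w$ of $2\mathsf g+4$ such labels whose transpositions generate $S_3$ and have product $e$. Then $\Sigma_{\emptyset,w}$ is the simple $3$-fold branched cover $\Sigma_{\mathsf g}\to S^2$, with all marked points coloured by $1$. By Theorem \ref{thm:A}(3), the stabilizer of $w$ in the braid group acts on $\Hom_\DD(1,w)=V_\CC(\Sigma_{\mathsf g})$ through lifts.

By a theorem of Hilden \cite{Hil76}, see also \cite{BE79}, every mapping class of $\Sigma_{\mathsf g}$ contains a lift of a homeomorphism of $S^2$ that preserves the branch set. After an isotopy, this homeomorphism fixes a disc around the base point. The monodromy is onto $S_3$, so after dragging that disc along a suitable loop, the lift fixes the fibre over the base point. The homeomorphism is then a braid that stabilizes $w$.
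\end{proof}

We have $\operatorname{FPdim}(\CC\wr S_3)=36\operatorname{FPdim}(\CC)^3$. So the conjecture of \cite{NR11}, that weakly integral categories have property F, would imply that weakly integral modular categories have finite projective images in every genus. For weakly group-theoretical $\CC$, the corollary and \cite{ENO11,GN21} give another proof of the closed surface case of a theorem of Li and Ruan \cite{LiR26}.

\section{Some observations and questions}

For $\CC=\Vect$ and $c=8$, the twists in the sector of a $3$-cycle are primitive ninth roots of unity. This is the anomaly found in \cite{EG22}, and it shows that $24$ cannot be replaced by $8$ in Proposition \ref{prop:unique}.

Proposition \ref{prop:unique} applies to any crossed extension with the right twists. It will therefore give Theorem \ref{thm:D} for a vertex operator algebra whenever the twisted modules of its $n$-th tensor power are known to form an $S_n$-crossed braided fusion category with the expected dimensions and twists. We do not prove this input here.

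Our proof of semisimplicity counts dimensions, and this leaves the following question open.

\begin{ques}
Is there a permutation extension with the analogous description for non-semisimple modular categories?
\end{ques}

\end{document}
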